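# Intermingled basins in the two-dimensional dissipative circle map

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional dissipative circle map has parameters at which two Cantor attractors coexist and their basins are intermingled on a set covering all but an arbitrarily small fraction of the area. On this set the basins contain no bands at any resolution.

**Keywords:** intermingled basins, riddled basin, circle map, Cantor attractor, renormalization

## 1. Introduction

The circle map is a standard model of a damped oscillator under periodic forcing. Its two-dimensional form, also called the dissipative standard map, describes the kicked rotor and the bouncing ball.

Hayase, Fukano and Nakanishi [1] studied its basins at parameters where two periodic orbits coexist. Their plots look like scattered dots, but they concluded that the basins consist of thin bands. The fraction $R(l)$ of a basin in bands narrower than $l$ decays like $l^\beta$, with $\beta=0.03$ or $0.06$.

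Two basins are intermingled on a set if every neighborhood of each of its points meets both in positive area. The known examples use invariant lines or circles of non-invertible maps [2–4], dimension at least three [3,5,6], or interval maps with critical points of high order [7]. The circle map with $0<b<1$ is an analytic, area-contracting diffeomorphism of a surface, and its folds are quadratic. To our knowledge, intermingled basins have not been established for such a map.

In this paper we prove that they occur in the circle map, and that they can fill nearly the whole phase space. The proof builds infinitely many nested stages. At each stage an orbit wanders until it reaches either a hole leading to the next stage or a much smaller leak leading back. Most orbits descend forever. Arbitrarily near each of them are orbits that climb back and reach the other attractor.

## 2. Two-dimensional circle map and intermingled basins

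The map $T$ is
$$
\theta_{i+1}=\theta_i+\Omega-\frac{K}{2\pi}\sin2\pi\theta_i+br_i \pmod 1,\qquad
r_{i+1}=br_i-\frac{K}{2\pi}\sin2\pi\theta_i .
$$
We take $\Omega=0$, so that $T$ commutes with $(\theta,r)\mapsto(-\theta,-r)$. The basin $B(A)$ is the set of points whose orbits converge to $A$. The constant $K_*\approx3.9$ is defined in §3.

**Theorem.** *Fix $\delta>0$ and an annulus $D=\{|r|\le \bar r\}$. There are parameters with $|K-K_*|<\delta$ and $0<b<\delta$ for which $T$ has two disjoint minimal Cantor sets $A_+$ and $A_-=-A_+$, and a closed invariant set $\Sigma$, with the following properties.*

1. *Each of $B(A_+)\cap\Sigma$ and $B(A_-)\cap\Sigma$ covers more than the fraction $\frac12-\delta$ of $D$.*
2. *Every open set that meets $\Sigma$ meets both of these sets in positive area.*

*The set $\Sigma$ is the closure of the stable manifold of a saddle of period two.*

No band of either basin can meet $\Sigma$. Hence $R(l)>1-2\delta$ for every $l>0$, and the common boundary of the two basins covers more than $1-2\delta$ of $D$.

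For the proof, lift $\theta$ to the line, write $r_i=\theta_i-\theta_{i-1}$, and put $u_i=(-1)^i2\pi\theta_i$. Then
$$
u_{i+1}=f(u_i)-b(u_i+u_{i-1}),\qquad f(u)=K\sin u-u. \tag{1}
$$
Let $S(u_{i-1},u_i)=(u_i,u_{i+1})$. This map is odd, and $T=-S$ in the coordinates $(u_{-1},u_0)$. We construct one attractor of $S$ on a cycle of even period. The parity of the arrival time then splits it into two attractors of $T$.

The constants in $C$, $O(\cdot)$, $\lesssim$ and $\asymp$ are independent of the stage and of the large integers $n$ below, unless stated otherwise.

## 3. One-dimensional maps

Two interval maps serve as limits. The first is $f$. For $3\le K\le5$ it has a critical point $c=\arccos(1/K)$ and a zero $m\in(2.2,\pi)$. The difference $f(c)-m$ is negative at $K=3$ and positive at $K=5$. Its derivative in $K$ is
$$
\sin c-\frac{\sin m}{1-K\cos m}>0.9-0.4 .
$$
So it has a single, simple zero $K_*$.

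The corresponding map $f_*$ sends $c\mapsto m\mapsto0$, and $0$ is repelling with multiplier $\Lambda=K_*-1$. The Schwarzian derivative is negative, since $2f'f'''-3f''^2\le-2K(K-1)$. By the theorems of Singer and Guckenheimer [8, Ch. II], such a unimodal map has only repelling cycles, and the preimages of $c$ are dense in $[0,m]$. Thus every subinterval has an iterate equal to $[0,m]$.

Let $p\in(c,m)$ be the interior fixed point. Let $\psi_-$ and $\psi_+$ be the inverse branches of $f$ to the left and right of $c$, and put $c_\pm=\psi_\pm(c)$.

The second map is $G_a(x)=(x^2+a_1)^2+a_2$. On the curve $a=(-d^2,\,d-d^4)$ its critical points are $0$ and $\pm d$, and $0\mapsto d\mapsto a_2$. With $s=d^3$,
$$
G_a(-a_2)+a_2=d\,\Pi(s),\qquad \Pi(s)=s^3(s-2)^2-2(s-1).
$$
The polynomial $\Pi$ changes sign on $[-1,-\frac12]$ and on $[2.2,2.5]$. On both intervals $\Pi'=s^2(s-2)(5s-6)-2>0$. The two simple roots give two *base points* $a$, one for each sign of $d$.

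At either base point, write $G_*=G_a$ and put $\xi=-a_2$ and $\zeta=\xi^2-d^2=\sqrt{2\xi}$. Then
$$
0.6<d^2<2,\qquad 1<\xi,\zeta<2,\qquad |d|<\xi .
$$
The map $G_*$ sends $\pm d\mapsto-\xi\mapsto\xi$, and $\xi$ is fixed with multiplier $4\xi\zeta$. Since $G_*(x)<x$ on $[|d|,\xi)$, every interval in $[-\xi,\xi]$ ending at a critical point has an iterate equal to $[-\xi,\xi]$. Finally,
$$
2G_*'G_*'''-3G_*''^2=-48(5x^4-2d^2x^2+d^4)<0 .
$$
So both $f_*$ and $G_*$ keep a negative Schwarzian derivative under $C^3$-small perturbations.

## 4. Two-dimensional maps

A *model* is a recurrence
$$
y_i=P(x_i,y_{i-1}),\qquad x_{i+1}=Q(y_i,x_i)
$$
depending on $a=(a_1,a_2)$. The functions $P(u,w)$ and $Q(u,w)$ are holomorphic for $|u|,|w|\le20$ and $|a_j|\le3$, and are real for real arguments. For some real $\nu,\eta$ and some $\epsilon$ below a small absolute constant, they satisfy
$$
|P-u^2-a_1|,\quad |Q-u^2-a_2|,\quad |\partial_wP/\nu-1|,\quad |\partial_wQ/\eta-1|\ \le\epsilon, \tag{2}
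$$
$$
0<|\nu|\le|\eta|^{100},\qquad |\eta|\le\epsilon^4. \tag{3}
$$
We show that the circle map contains a model, and that every model contains another.

### 4.1 A cycle through two folds

Consider a real holomorphic recurrence $u_{i+1}=\phi_i(u_i,u_{i-1})$ with two parameters. A *fold* is a place where $\partial_1\phi_i$ vanishes, or nearly does.

Take a reference segment $\bar u_0,\dots,\bar u_n$ from one fold to another. Let the end terms $u_0,u_n$ range over discs of a small fixed radius $\rho$. Suppose that solving each interior equation for $u_i$ gives a contraction of a product of discs about the $\bar u_i$ into its interior. Its fixed point is holomorphic in the end terms and the parameters. We call this family of solutions a *leg*, and write $U=u_1$ and $V=u_{n-1}$.

The derivative $\partial U/\partial u_n$ is the reciprocal of $\partial u_n/\partial u_1$. So it has no zeros and has modulus at least $C^{-n}$. Computing the Jacobian of $(u_0,u_1)\mapsto(u_{n-1},u_n)$ gives
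$$
\Big|\frac{\partial V}{\partial u_0}\Big|=\Big|\frac{\partial U}{\partial u_n}\Big|\prod_{0<i<n}|\partial_2\phi_i|. \tag{4}
$$

Let leg 1 run from an "$x$-fold" to a "$y$-fold", and let leg 2 run back. Write $w,x,y,z$ for successive end terms. An orbit follows this cycle exactly when
$$
\Phi=\phi(x,V_2(w,x))-U_1(x,y)=0,\qquad
\Psi=\phi(y,V_1(x,y))-U_2(y,z)=0,
$$
where $\phi$ is the function at the fold in question. We make two assumptions.

**(A1)** The functions $\Phi,\Psi$ are bounded, and $|\partial_x^2\Phi|,|\partial_y^2\Psi|\gtrsim1$. The equations $\partial_x\Phi(y,x,y)=\partial_y\Psi(x,y,x)=0$ have a solution near the folds, called the *center*. The values $\mu_1,\mu_2$ of $\Phi,\Psi$ at the center can serve as parameters on $|\mu|\le\rho'$.

**(A2)** The derivatives $\partial_w\Phi,\partial_y\Phi,\partial_x\Psi,\partial_z\Psi$ have no zeros, and the modulus of each varies by a factor at most $e^N$, where $N\ge1$. The last two have modulus at most $\tau$.

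At the center, with $\mu=0$, put $e_1=\partial_y\Phi$ and $e_2=\partial_z\Psi$. Let $J_j$ be the product of $|\partial_2\phi_i|$ over leg $j$, including its final fold.

**Lemma 1.** *Measure the end terms from the center. There are real scales with*
$$
|h_1|\asymp|e_1^2e_2|^{1/3},\qquad |h_2|\asymp|e_1e_2^2|^{1/3},
$$
*such that in the variables $(W,X,Y,Z)=(w/h_2,\,x/h_1,\,y/h_2,\,z/h_1)$ the cycle is a recurrence $Y=P(X,W)$, $Z=Q(Y,X)$ satisfying (2). Here*
$$
|\nu|=J_2|e_2/e_1|,\qquad |\eta|=J_1|e_1/e_2|,
$$
*and $\epsilon$ is any small number exceeding $C(\epsilon_0+|\nu|+|\eta|)$, where $\epsilon_0=N\tau^{1/4}+N(h_1^2+h_2^2)/\rho'$.*

*Proof.* By the Borel–Carathéodory inequality, the logarithms of the four derivatives in (A2) have gradient $O(N)$ in the variables and $O(N/\rho')$ in $\mu$. For variables $O(\tau^{1/4})$ and $\mu=O(h_1^2+h_2^2)$ we therefore have
$$
\Phi=\mu_1+\kappa_1x^2+e_1y+\tilde e_1w,\qquad
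\Psi=\mu_2+\kappa_2y^2+e_2z+\tilde e_2x, \tag{5}
$$
with a factor $1+O(\epsilon_0)$ on each term other than $\mu_j$. Here $|\kappa_j|\asymp1$. By (4), $|\tilde e_1|=J_2|e_2|$ and $|\tilde e_2|=J_1|e_1|$.

Define $h_j$ and $a_j$ by
$$
\kappa_1h_1^2=-e_1h_2,\qquad \kappa_2h_2^2=-e_2h_1,\qquad \mu_j=\kappa_jh_j^2a_j .
$$
Then $|h_j|\lesssim\tau^{1/3}$. With the same error factors, the equations become
$$
Y=a_1+X^2+\nu W,\qquad Z=a_2+Y^2+\eta X,
$$
where $\nu=-\tilde e_1/e_1$ and $\eta=-\tilde e_2/e_2$. The implicit function theorem gives (2). ∎

The real *box* $|W|,|X|\le3$ embeds in the old phase space through leg 2. A point of the box is *trapped* if $X$ and all later terms have modulus below 3, and *escaping* otherwise. An arc in the box is *mixed* if it contains points of both kinds.

**Lemma 2.** *Let $a$ be real with $|a_j|\le2$. A mixed arc has a subarc that follows the cycle to the end of some leg, where its final term runs from that of a trapped point to distance $\rho$ from the fold. This happens at most $C\log|h_1h_2|^{-1}$ legs after the escaping point first has a term of modulus at least 3.*

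*Proof.* Suppose an orbit follows the legs with its end terms in the open discs. Then $\Psi=0$ forces $|y|\lesssim\tau^{1/2}$, and $\Phi=0$ forces $|x|\lesssim\tau^{1/4}$. So (5) applies. Once a rescaled term has modulus at least 3, each later term has at least twice the modulus of the preceding one. The escaping point can thus follow only the stated number of legs.

Parametrize the arc starting from a trapped point. Take the first leg that some of its points fail to follow with final term in the open disc. The points that do follow it form an open set. At the first point outside this set the orbit still follows the leg, and its final term is at distance $\rho$. ∎

### 4.2 The $0<b\ll1$ case

Let $n$ be large and put $\lambda=\Lambda^n$. Recurrence (1) has two legs $A$ and $B$ of length $n$ from $c$ to $c$. Their interior reference terms, read backwards, are
$$
A:\ \psi_-c,\ \dots,\ \psi_-^{n-2}c,\ \psi_+\psi_-^{n-2}c,\qquad
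B:\ c_+,\ \psi_-c_+,\ \dots,\ \psi_-^{n-3}c_+,\ \psi_+\psi_-^{n-3}c_+ .
$$
All but boundedly many terms lie near the repelling point $0$. So the contraction holds, in a weighted maximum norm, on a fixed complex neighborhood of $(K,b)=(K_*,0)$. The legs differ by $O(b)$ from those for $b=0$. In particular, $V_A(w,x)=\psi_-(x)+O(b)$ and $V_B(w,x)=\psi_+(x)+O(b)$.

For $|K-K_*|\le\lambda^{-0.9}$ and $b=o(1/\lambda)$,
$$
\partial_yU_A(x,y)=-\frac{\chi(y)+o(1)}{\lambda},\qquad
U_A(x,c)-U_B(x,z)=\frac{\sigma(z)+o(1)}{\lambda}, \tag{6}
$$
with $\chi(c)>0$, $\sigma(c)>0$ and $\sigma'\ne0$. For $b=0$ these follow from the linearization of $f$ at $0$, and $\sigma(c)>0$ because $c_+>c$. The first persists because $\log\partial_yU_A$ has derivatives $O(n)$. The second changes by $O(b)$.

At a fold with incoming leg $I$ and outgoing leg $O$, the equation is $E_{IO}=0$, where
$$
E_{IO}(w,x,y)=f(x)-bx-bV_I(w,x)-U_O(x,y).
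$$
Put $v=E_{AA}(c,c,c)=f(c)-m+O(|b|+\lambda^{-0.9})$. By §3 we may use $(v,b)$ as parameters. We restrict them to $|v|,|b|\lesssim b_n$, where
$$
b_n=\lambda^{-2+2^{-100}} .
$$
Let $\kappa=-f''(c)/2$ and $\chi=\chi(c)$. For $q,q'=o(1)$,
$$
E_{AA}(w,c+q,c+q')=v-\kappa q^2(1+o(1))+\frac{\chi q'}{\lambda}(1+o(1))+O(|bq|+|b|^{n-1}). \tag{7}
$$

Leg 1 is $A$. Leg 2 consists of 100 copies of $A$ followed by $B$, with junction terms $c+q_1,\dots,c+q_{100}$. By (6) and (7), the junction equations read
$$
\kappa q_{100}^2\sim\frac{\sigma(z)}{\lambda},\qquad
\kappa q_i^2\sim\frac{\chi q_{i+1}}{\lambda}\quad(i<100).
$$
Take the positive roots for $i\ge2$ and the negative root for $i=1$. Then $|q_i|\asymp\lambda^{-1+2^{i-101}}$, so the neglected terms are indeed $o(q_i^2)$. Each square root halves relative errors, and the dependence on the preceding junction is $O(b^{n-1})$. Hence this is a leg. Moreover, $q_1$ is asymptotic to a negative constant times $\lambda b_n\,\sigma(z)^{2^{-100}}$.

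The center lies within $O(b)$ of $(c,c)$. The $x$-fold is reached through $c_+$ and the $y$-fold through $c_-$. Therefore
$$
\mu_1=v-(c_+-c_-)b+o(b_n),\qquad \mu_2=v-\kappa'b_n+o(b_n),
$$
with a constant $\kappa'>0$. Thus $\mu/b_n$ is uniformly close to an invertible affine function of $(v,b)/b_n$, whose zero has $b>0$. This gives (A1) with $\rho'\asymp b\asymp b_n$.

Assumption (A2) holds with $N=O(n)$ and $\tau\asymp b$. Also $|e_1|\asymp1/\lambda$, $|e_2|\asymp b$, $J_1=b^n$ and $J_2=b^{101n}$, with $b$ evaluated at $\mu=0$. Lemma 1 gives
$$
b^{0.84}\le|h_2|\le|h_1|\le b^{0.66},\qquad b^n\le|\eta|\le b^{n-1},\qquad |\nu|\le b^{101n}. \tag{8}
$$
We obtain a model with $\epsilon=b^{1/7}$. Its cycle has the even period $102n$, and $|q_i|\ge b^{0.51}$.

### 4.3 The renormalized case

Now take any model. Choose the base point with $d\eta>0$, and let $a$ be near it. Write $F(w,x)=(P(x,w),\,Q(P(x,w),x))$ and $G(x)=Q(P(x,0),x)$. In the $x$-coordinate, $F$ differs from $G$ by $O(\nu)$. Let $\tilde\xi$ be the point near $-\xi$ that $G$ maps to its fixed point near $\xi$.

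Leg 1 has reference segment $(x_0,y_0,x_1,y_1)=(0,-d^2,d,0)$. Leg 2 runs from $y_1=0$ to $x_n=0$. Its terms are obtained backwards by positive square roots, except for $x_2$, which is negative. All interior terms have modulus above $0.6$, so the inverse steps contract. Take
$$
n=\Big\lceil\frac{1.15\log|\eta|^{-1}}{\log4\xi\zeta}\Big\rceil .
$$
All but boundedly many $x_i$ lie so near $\xi$ that $|G'(x_i)|$ is between $(4\xi\zeta)^{0.99}$ and $(4\xi\zeta)^{1.01}$. Hence
$$
|\eta|^{1.2}\le|\partial_zU_2|\le|\eta|^{1.1},\qquad |U_2-\tilde\xi|\le|\eta|^{1.1}. \tag{9}
$$

Up to $O(\epsilon)$, the fold equations are
$$
\Phi=x^2+a_1+\sqrt{\pm\sqrt{y-a_1}-a_2},\qquad \Psi=y^2+a_2+\xi(a),
$$
where $\pm$ is the sign of $d$ and $\xi(a)$ is the fixed point of $G_a$ near $\xi$. For these limiting equations, $\mu_1=0$ is the curve of §3. On it $\mu_2$ has a simple zero at the base point, because the root of $\Pi$ is simple. So (A1) holds with $\rho'\asymp1$.

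By (4) and (9), assumption (A2) holds with $N=O(n)$ and $\tau=|\eta|^{1.1}$. Also $|e_1|\asymp1$, $J_1\asymp|\nu\eta^2|$ and $J_2\le(4|\nu\eta|)^{n-2}$. Marking the new quantities by primes, Lemma 1 gives
$$
|\eta|^{0.4}\lesssim|h_1|\le|\eta|^{1/3},\qquad |\eta|^{0.8}\lesssim|h_2|\le|h_1|,\qquad
|\nu\eta|\le|\eta'|\le|\nu|,\qquad |\nu'|\le|\eta'|^{100}. \tag{10}
$$
This is a new model with $\epsilon'=|\eta|^{1/4}\le\epsilon$. Its whole parameter range lies within $O(\epsilon)$ of the old base point.

The critical point near $-d$ is not used by the cycle, and it creates the leak. The function $\min_yQ(y,x)$ has derivative $\eta(1+O(\epsilon))$. The two local minima of $G$ equal its values at points $\pm d+O(\epsilon)$, up to $O(\eta^2)$. The minimum near $d$ is $U_2+\mu_2+O(\nu)$, which is $\tilde\xi+O(|\eta|^{1.1})$. Since $d\eta>0$, it follows that
$$
\tilde\xi-\min_{x\approx-d}G(x)\asymp|\eta| \quad\text{and is positive.} \tag{11}
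$$

Repeating the construction gives models $k=1,2,\dots$ with nested compact sets of real parameters. From now on $(K,b)$ is a point common to all of them.

## 5. Analysis of the basins

Stage 0 is the map $S$, and stage $k\ge1$ is the map $F$ of the $k$-th model. At each stage we write points as $(w,x)$, and $x_t$ is the second coordinate after $t$ steps. Primes refer to the next stage and its base point. Lengths on curves are measured in $x$.

### 5.1 Curves and holes

A graph $w=\gamma(x)$ is *regular* under the following conditions.

- At a stage $k\ge1$: $|\gamma|\le3$ and $\|\gamma\|_{C^3}\le|\eta|^{-10}$.
- At stage 0: $\|\gamma\|_{C^3}\le C_0$, and $\gamma$ is within $b^{0.99}$ of $\psi_+$ or of $\psi_-$ on $|x-c|\le\rho$. The large constant $C_0$ is fixed before $n$.

Each stage has an outer saddle, near $x=0$ at stage 0 and near $x=\xi$ otherwise. Its local stable manifold is nearly vertical, and so is the preimage of that manifold near $x=m$ or $x=-\xi$. These two curves are the *outer walls*. A regular curve joining them is *full*.

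Suppose a regular curve passes a fold of the cycle. At stage 0 this happens near $c$, where $\psi_+$ gives the $x$-fold and $\psi_-$ the $y$-fold. At other stages it happens near $0$ or $d$.

Using the curve in place of the incoming leg changes the fold equation slightly. At stage 0 the change is $O(b^{1.99})$, with derivatives $O(b)$. At other stages it is $O(\nu\eta^{-30})$ in $C^3$. By (8) and (10), the rescaled change is $O(\epsilon')$ in $C^3$.

Let $s$ be the rescaled fold coordinate on the curve. Points with $|s|\le3$ therefore follow the cycle to the next $x$-fold, where they arrive at
$$
(W,X)=(Y,\,Y^2+a_2')+O(\epsilon'),\qquad Y=s^2+a_1'\ \text{ or }\ Y=s . \tag{12}
$$
The two cases correspond to the $x$-fold and the $y$-fold, and the error is in $C^3$. We call (12) the *entry map*.

The *hole* at this fold is the open interval of $s$ whose image lies to the left of the right outer wall of the next stage. Up to $O(\epsilon')$, it is $|s|<\xi'$ or $|s|<\zeta'$. At stages $k\ge1$ there is a third hole, the *leak*. It is the interval near $-d$ that is mapped to the left of the left outer wall. By (11) its length is $\asymp|\eta|^{1/2}$.

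Call the points of the outer walls, the endpoints of holes, and their forward images *wall points*. Each converges to the outer saddle of this stage or of the next.

Surround each hole $H$ by an interval $\hat H$, of radius $b^{0.6}$ at stage 0 and of small fixed radius otherwise. The description of the legs shows that a forward image of a wall point can lie in $\hat H$ only as an endpoint of $H$. For the leak this never happens.

**Lemma 3.** *On a full curve, let $I$ be a component of the set of points that avoid the holes before time $t$. Then $x_t$ is a diffeomorphism on $I$, with negative Schwarzian derivative if $t\geq1$. The image of $I$ ends at wall points. If this image meets a hole $H$, it covers $\hat H$.*

*Proof.* At a stage $k\ge1$, one step along a regular curve is $C^3$-close to $G_*$. Outside the holes its derivative has modulus $\gtrsim|\eta|^{0.8}$. The image graph therefore has $C^3$ norm $O(|\eta|^{-4})$ and is regular.

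At stage 0, a step from $|x-c|\ge\rho$ is $C^3$-close to $f_*$, and its image is regular. After a point with $|x-c|<\rho$, treat up to ten steps as one block. The block is $C^3$-close to an iterate of $f_*$ with a nondegenerate critical point, so its Schwarzian derivative is negative.

Outside the hole, the first image in the block has derivatives of orders $1,2,3$ bounded by $Cb^{-0.84}$, $Cb^{-2.52}$ and $Cb^{-4.2}$. The following steps take place near $m$ or $0$, where the graph enters (1) only through $b\gamma$. They are noncritical, and each improves these bounds by a factor $O(b)$ until they are $O(1)$. So the tenth image is regular. Composition preserves a negative Schwarzian derivative, which proves the first claim.

An end of $I$ either lies on an outer wall or has hit the boundary of a hole. So its image is a wall point.

Suppose this image lies in $\hat H$. Then it is an endpoint of $H$. It was earlier an endpoint of the preceding hole of the cycle, and at that time the image of $I$ lay outside that hole. Points just outside one hole of the cycle are mapped just outside the next. By monotonicity the image of $I$ misses $H$. ∎

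We use the Koebe principle [8, Ch. IV] in the following form. Let $g$ be a diffeomorphism with negative Schwarzian derivative, whose image extends beyond an interval $J$ by at least $\kappa|J|$ on both sides. Then the distortion of $g$ on $g^{-1}(J)$ is at most $(1+1/\kappa)^2$.

**Lemma 4.** *Almost every point of a full curve lands in a hole. At stages $k\ge1$, the points whose first hole is the leak have total length $O(|\eta|^{0.1})$.*

*Proof.* Let $H$ be the leak. By §3, a bounded iterate of $G_*$ maps the middle third of $\hat H$ over a neighborhood of $0$. So the middle half of $\hat H$ contains an interval $J$ of length $\asymp|h_1|$ whose points land in a hole within a bounded time.

Take any $t$ and any $I$ whose image meets $H$. By Lemma 3 and Koebe, the part of $I$ sent to $H$ is at most $C|\eta|^{1/2}/|h_1|$ times the part sent to $J$. A point visits $J$ only boundedly often before it lands. Summing over $t$ and $I$, and using (10), gives the second claim.

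For the first claim, constants may depend on the stage. When the leak is removed from an image arc, each adjacent piece reaches to the end of $\hat H$. When another hole is removed, each adjacent piece reaches to $|s|=3$, so its entry image contains a mixed arc. By Lemma 2 and §3, each piece meets a hole again within a bounded time.

Pull that hole back. We find that the image of every $I$ contains an interval that lands within a bounded time, and whose length and distance from the ends are bounded below.

Fix $\delta'>0$. The same Koebe comparison shows that the parts of the $I$ mapped at least $\delta'$ from the ends have finite total length, summed over all $t$. By the Borel–Cantelli lemma, for almost every point that never lands, the distance to the nearer end tends to zero.

The nearer end is then eventually always the image of the same wall point. But an arc crossing the stable manifold of a saddle transversally is stretched. So the point must be that end itself, and there are only countably many ends. ∎

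### 5.2 Orbits that descend forever

Suppose a point first lands in a hole other than the leak. Suppose also that its coordinate $s$ is at least $\epsilon'^{1/3}$ from $\{0,\pm d',\pm\xi'\}$ at the $x$-fold, or from $\{0,\pm\zeta'\}$ at the $y$-fold. We then call its entry image its *successor*.

Even at half that distance, (12) gives $|dX/ds|\gtrsim\epsilon'^{1/3}$, and $X$ lies inside $[-\xi',\xi']$ by $\gtrsim\epsilon'^{2/3}$. These parts of the hole thus map to at most four arcs between the outer walls, with $C^3$ norm $O(\epsilon'^{-5/3})$. By (3), each extends to a full regular curve of the next stage.

Let $\Delta_k$ be the supremum, over full curves of stage $k$, of the length of the set of points without an infinite chain of successors. The sets of first landing are disjoint, and by Lemma 3 they map onto the holes with bounded distortion. Lemma 4 therefore gives
$$
\Delta_k\le C\big(|\eta|^{0.1}+\epsilon'^{1/3}+\epsilon'^{-1/3}\Delta_{k+1}\big),
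$$
where the first term is absent for $k=0$.

The same inequality holds for chains of finite length, with the length reduced by one on the right. For $k\ge1$ we have $\epsilon'=|\eta|^{1/4}$ and $|\eta'|\le|\eta|^{100}$. Induction on the length, followed by a monotone limit, gives
$$
\Delta_k\le|\eta_k|^{1/20}\quad(k\ge1),\qquad \Delta_0=O(b^{1/21}). \tag{13}
$$

We next identify the attractors. A point of stage 1 with an infinite chain eventually has a trapped orbit at each stage $l$. Two trapped orbits of stage $l$ differ termwise by at most 6. Passing to the preceding stage multiplies such differences by at most $C|h_1|<\frac12$. At stage 1 the two orbits therefore stay within $2^{4-l}$ of each other.

It follows that all points with infinite chains have the same limit set $A_1$ under the first model, and that $A_1$ is minimal. The $l$-th return map partitions $A_1$ into finitely many closed sets of diameter $O(2^{-l})$, so $A_1$ is totally disconnected.

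The set $A_1$ is also infinite. Indeed, at stage $l$ it contains an orbit that passes the $x$-fold only once in $n$ steps, and these $n$ tend to infinity with $l$. Hence $A_1$ is a Cantor set.

Regard $A_1$ as a subset of the original plane, and put
$$
A_+=\bigcup_{i<102n}T^iA_1,\qquad A_-=-A_+,
$$
with $n$ as in §4.2. Since $102n$ is even, both sets are minimal for $T$.

The terms of that cycle are all at least $-o(1)$, and the cycle passes near $(c_+,c)$ only at $A_1$. So $A_-$ misses $A_1$, and the two minimal sets are disjoint. If $S^tz$ is a point of stage 1 with an infinite chain, then $z\in B(A_+)$ for even $t$, and $z\in B(A_-)$ for odd $t$.

### 5.3 Intermingling

Write $p$ also for the saddle of $S$ near $(p,p)$. The points $\pm p$ form an orbit of period two for $T$. Let $\Sigma$ be the closure of its stable manifold.

**Lemma 5.** *Every mixed arc, at any stage, meets $W^s(p)$.*

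*Proof.* Lemma 2 turns a mixed arc of stage $k+1$ into an arc of stage $k$. Its $x$-projection starts near a critical point and has length bounded below.

If $k=0$, a bounded iterate of $f_*$ maps a compact part of this projection over a neighborhood of $p$. The arc then crosses the nearly vertical local stable manifold of $p$.

If $k\ge1$, the arc contains a trapped point, and a bounded iterate of $G_*$ covers a neighborhood of $-d$. So either some point has already escaped, or some point reaches the local minimum of $G$ near $-d$. In the latter case it escapes by (11), since $|\nu|\ll|\eta|$. Thus the arc is mixed at stage $k$, and induction finishes the proof. ∎

**Lemma 6.** *A point of a full curve of stage 1 with an infinite chain of successors lies in $\Sigma$.*

*Proof.* Suppose not. Then a subarc through the point misses $W^s(p)$. We follow it through the stages, obtaining arcs of length $\ell_k>0$ through the successors.

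By Lemma 3 and Koebe, the interval about the current point that lands on $|s|\le3$ has length $O(|\eta_k|^{1/3})$. On this interval $|ds/dx|\gtrsim|\eta_k|^{-1/3}$.

The arc must lie in this interval. Otherwise its entry image would join the successor, which is trapped, to a point with $X=3$, contradicting Lemma 5. So $\ell_k\lesssim|\eta_k|^{1/3}$.

Keep the part of the arc within $\frac12\epsilon'^{1/3}$ of the landing coordinate $s$, and apply the entry map. This gives
$$
\ell_{k+1}\gtrsim\min\big(\ell_k|\eta_k|^{-1/4},\ |\eta_k|^{1/6}\big).
$$
The second alternative is excluded by $\ell_{k+1}\lesssim|\eta_{k+1}|^{1/3}$. Hence $\ell_{k+1}\ge2\ell_k$ for all $k$, which is impossible. ∎

*Proof of the Theorem, part 1.* For $m<|u|<\pi$ we have $|f_*(u)|<|u|$ and $f_*'(u)\ne0$. So, apart from a set of length less than $\delta$, the interval $(-\pi,\pi)$ is a finite union of compact intervals of the following kind. An iterate of $f_*$ maps each of them diffeomorphically into $\pm\big((0,m)\setminus\{c\}\big)$.

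For small $b$, consider the corresponding parts of the circles $r=\mathrm{const}$ in $D$. They map, with derivatives bounded above and below, onto arcs that extend to full curves of stage 0 or to their mirror images. This fixes $C_0$.

By (13) and Fubini's theorem, for large $n$ more than $1-2\delta$ of $D$ consists of points that, up to reflection, have an image with an infinite chain. By §5.2 and Lemma 6, these points lie in $\Sigma$ and in one of the two basins. The reflection preserves $D$ and $\Sigma$ and exchanges the basins. This proves part 1.

*Proof of the Theorem, part 2.* By symmetry we may assume that the open set meets $W^s(p)$. An image of it then contains a rectangle of horizontal segments crossing the local stable manifold of $p$.

For every large $t$, each segment has a subarc whose $t$-th image is a regular arc over a fixed neighborhood of $p$. The preimages of $c$ under $f_*$ are dense. So a fixed number of further noncritical steps carries a part of this arc across one of the two holes, the same one for all $t$.

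By (12) and (13), a set of positive length on each segment therefore arrives at stage 1 with an infinite chain. It does so at time $t+t_0$, where $t_0$ does not depend on $t$. Take $t$ of each parity in turn. Lemma 6 and Fubini's theorem give positive area in both $B(A_+)\cap\Sigma$ and $B(A_-)\cap\Sigma$. ∎

## 6. Summary and discussions

We have shown that the dotted picture of two basins in the circle map can persist at every resolution, on all but an arbitrarily small fraction of the area. This is consistent with [1], where the attractors are periodic and their basins are open. The two situations are adjacent: choosing $a=(0,0)$ in the $k$-th model gives a mirror pair of periodic attractors, and these parameters converge to ours.

The theorem has two limits. The parameters are exceptional, with very small $b$. Also, we do not describe the remaining fraction $2\delta$ of the area, and we do not know whether the basins have points outside $\Sigma$.

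The closest earlier result is that of van Strien [7], who obtained two Cantor attractors with intermingled basins for interval polynomials. It rests on the wild attractors of Bruin, Keller, Nowicki and van Strien [9], which need a high critical order. Comparing the chance of descending with the chance of escaping is the idea of [9], and of Avila and Lyubich [10] in the complex plane.

Unimodal maps with negative Schwarzian derivative and a quadratic critical point have no wild attractor [11]. In our construction the second dimension supplies what is missing. The small coefficient $\eta$ splits one critical value into two, of which one continues the cycle and the other opens the leak.

The appearance of $G_a$ in planar maps was observed by Milnor [12] and proved by Berger [13], who also used the splitting of a critical value by its past. Our legs are a form of the cross coordinates of Shilnikov used in [13]. The additions here are the self-reproducing class (2)–(3), whose hole is larger than its leak, and the control of nearly all of the area from the first stage on.

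For chaotic attractors on surfaces, the known results point the other way. A transitive $C^{1+\alpha}$ surface diffeomorphism has at most one SRB measure [14], and the Benedicks–Carleson attractors attract almost every point near them [15]. The attractors found here are not chaotic, so these results do not apply to them.
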